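\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator\curl{curl}
\DeclareMathOperator\sech{sech}
\DeclareMathOperator\sign{sign}
\DeclareMathOperator\diag{diag}
\newcommand\RR{\mathbb R}
\newcommand\TT{\mathbb T}
\newcommand\ZZ{\mathbb Z}
\newcommand\ga\gamma
\newcommand\la\lambda
\newcommand\hp{\tfrac\pi2}
\newcommand\qp{\tfrac\pi4}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Nonintegrability and chaos in ABC flows]{ABC flows are almost surely nonintegrable,\\ and chaotic if they do not vanish}
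\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for almost every value of its three coefficients, the ABC flow has no nonconstant real analytic first integral and has a set of invariant tori of positive volume. Almost every ABC flow without zeros also has a horseshoe, and so does every ABC flow whose coefficients are the sides of an obtuse triangle. The flow that H\'enon simulated in 1966 is shown to be nonintegrable too. Arnold proposed the ABC family in 1965 as the test case for his conjecture that typical Beltrami fields have complicated streamlines, and chaos had been established in it only near the integrable members. The proofs need no computer assistance. They combine isolating boxes, the global analytic continuation of a homoclinic orbit, and an order structure that the flow preserves in a cube around each zero.
\end{abstract}

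\maketitle

\section{Introduction}

A vector field on the flat torus $\TT^3:=(\RR/2\pi\ZZ)^3$ is a Beltrami field if $\curl u=\la u$ for a constant $\la\neq0$. Such a field is a steady Euler flow with constant Bernoulli function, so it escapes Arnold's theorem on the integrability of steady flows. In the note where he announced that theorem~\cite{Ar65}, Arnold conjectured that the streamlines of Beltrami fields are as complicated as the orbits of celestial mechanics, where invariant tori coexist with homoclinic tangles. His example was the ABC flow
\begin{equation}\label{ABC}
u=(A\sin z+C\cos y,\;B\sin x+A\cos z,\;C\sin y+B\cos x)\,.
\end{equation}
Up to translations, these are all the Beltrami fields with $\la=1$. They are integrable when $ABC=0$. H\'enon~\cite{He66} found numerical evidence of chaos for $(A,B,C)=(\sqrt3,\sqrt2,1)$, and since the study of Dombre et al.~\cite{DFG} the flow has been expected to be nonintegrable and chaotic whenever $ABC\neq0$.

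Much is known about Arnold's conjecture when the domain contains many wavelengths. Enciso, Peralta-Salas and Romaniega~\cite{EPR} proved that a Gaussian random Beltrami field on $\RR^3$ has horseshoes and knotted invariant tori almost surely, and that the same holds on $\TT^3$ with a probability that tends to~$1$ along suitable eigenvalues $\la\to\infty$. Berger, Florio and Peralta-Salas~\cite{BFP} constructed Beltrami fields on $\RR^3$ with universal dynamics. Both works use an approximation theorem to place a prescribed local picture somewhere in the field. This gives no almost sure statement in a fixed eigenspace, which is finite dimensional.

In this paper we prove almost sure statements in the eigenspace that Arnold chose. We say that a field is \emph{chaotic} if it has a hyperbolic periodic orbit with a transverse homoclinic orbit. This condition is $C^1$-open. It implies that the field has a horseshoe and positive topological entropy, and that all its analytic first integrals are constant~\cite{Mo73}.

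\begin{theorem}\label{T.main}
For Lebesgue almost every $(A,B,C)\in\RR^3$, the field~\eqref{ABC} has the following properties:
\begin{enumerate}
\item Every real analytic first integral of $u$ on $\TT^3$ is constant.
\item The invariant tori of $u$ fill a set of positive volume.
\item If $u$ has no zeros, it is chaotic.
\end{enumerate}
\end{theorem}

The field has no zeros exactly when one of the numbers $A^2,B^2,C^2$ exceeds the sum of the other two. Under the standard Gaussian measure of the eigenspace, these numbers are independent exponential variables with the same law, so this happens with probability~$\frac34$.

\begin{corollary}
A standard Gaussian Beltrami field on $\TT^3$ with eigenvalue~$1$ almost surely has a positive volume of invariant tori and no nonconstant analytic first integral. With probability at least~$\frac34$, these tori coexist with a horseshoe.
\end{corollary}

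\subsection{Earlier results on ABC flows}

The known results on chaos and on real analytic integrals are of two kinds. The first is perturbative. When one coefficient is small, the splitting of separatrices was studied by Ziglin~\cite{Zi87}, Zhao, Kwek, Li and Huang~\cite{ZKLH} and Chicone~\cite{Ch95}, and the persistence of invariant tori by Huang, Zhao and Dai~\cite{HZD}. Obstructions to regular $C^1$ integrals near integrable cases were obtained in~\cite{LV,SL}. The second kind requires two equal coefficients. The flow then has straight streamlines, and Ziglin~\cite{Zi96,Zi03} and Maciejewski and Przybylska~\cite{MP} proved nonintegrability results by studying the variational equation along them.

Away from the integrable cases, Xin, Yu and Zlato\v s~\cite{XYZ} constructed periodic orbits for coefficients close to $A=B=C=1$. We know of no earlier proof of chaos, or of analytic nonintegrability, for a set of parameters of positive measure outside the perturbative regime.

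\subsection{ABC flows without zeros}

By symmetry one can assume that $A\geq B\geq C\geq0$. The third item of Theorem~\ref{T.main} is a consequence of the second part of the following result. The first part has no exceptional parameters, and applies for instance to $(A,B,C)=(3,2,2)$ or $(4,3,2)$.

\begin{theorem}\label{T.chaos}
Let $A>B>0$.
\begin{enumerate}
\item If $0<C\leq B$ and $B^2+C^2<A^2\leq(B+C)^2$, the ABC flow is chaotic.
\item There is a number $\rho_*\approx0.30$ with the following property. If $B/A\neq\rho_*$ and
\[
C_1<C_*:=\min\big\{B,\sqrt{A^2-B^2}\big\}\,,
\]
then the ABC flow is chaotic for all but finitely many $C\in[0,C_1]$.
\end{enumerate}
In particular, the chaotic flows form an open and dense subset of full measure of the ABC flows without zeros.
\end{theorem}

\begin{remark}
Enciso, Kepplinger and Peralta-Salas~\cite{EKP} used chaos to show that certain nearly integrable ABC flows are isolated among analytic steady Euler flows, up to their own eigenspace. Their argument now applies to almost every ABC flow without zeros. Indeed, an analytic steady flow $v$ that is $C^1$-close to it is chaotic and does not vanish. Hence its Bernoulli function is constant and $\curl v=fv$. The first integral $f$ is constant too, and being an eigenvalue close to~$1$ it equals~$1$.
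\end{remark}

\subsection{ABC flows with zeros}

When $A^2\leq B^2+C^2$, define nonnegative numbers $a,b,c$ by
\begin{equation}\label{abc}
b^2+c^2=A^2\,,\qquad a^2+c^2=B^2\,,\qquad a^2+b^2=C^2\,.
\end{equation}
Up to a common sign, the eigenvalues of $Du$ at a zero are the roots of
\begin{equation}\label{cubic}
P(\la):=\la^3-(a^2+b^2+c^2)\la+2abc\,.
\end{equation}
Let $\la_1\leq\la_2$ be the two nonnegative roots.

\begin{theorem}\label{T.zeros}
Let $A>B>C>0$ and $A^2\leq B^2+C^2$. If $\la_2$ is not a rational multiple of $\la_1$, every real analytic first integral of the ABC flow on $\TT^3$ is constant.
\end{theorem}

If $A^2=B^2+C^2$, then $\la_1=0<\la_2$, so the theorem covers H\'enon's flow.

These results do not settle everything that is expected. We do not prove that ABC flows with zeros are chaotic, nor that the exceptional sets contain only the flows with $ABC=0$. We also make no claim about the volume of the chaotic region.

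\subsection{Some technical remarks}

A horseshoe cannot be followed over a long interval of parameters, because it may be destroyed in a tangency. What we follow is a single symmetric homoclinic orbit. Its splitting angle is analytic along the curve of solutions, and a classical Melnikov computation shows that it is nonzero near $C=0$. As in Dancer's global bifurcation theory~\cite{Da73}, the curve can be continued through folds and singular points. The main task is thus to prove that the periodic orbit stays hyperbolic, and the homoclinic orbit stays in a compact family, for all $C<C_*$.

The other arguments use Wa\.zewski's topological principle~\cite{Co78} in boxes whose faces are convex for the flow. We shoot from the symmetry axes of the field, as was done in~\cite{XYZ} to find periodic orbits. In one of the boxes the flow is cooperative, in the sense of the theory of monotone systems~\cite{Sm95}. When there are zeros, this yields heteroclinic orbits that take the place of Ziglin's straight streamlines. We cannot compute them, but we show that an analytic first integral would force them to be analytic curves with an irrational or infinite order of contact.

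\subsection{Outline of the paper}

Section~\ref{S.boxes} introduces the symmetries and the boxes. In Section~\ref{S.periodic} we construct a hyperbolic and an elliptic periodic orbit, and obtain the invariant tori. Theorem~\ref{T.chaos} is proved in Section~\ref{S.chaos}, and Theorems~\ref{T.zeros} and~\ref{T.main} in Section~\ref{S.zeros}.

\section{Symmetries and isolating boxes}\label{S.boxes}

\subsection{The equations}

Translating a coordinate by $\pi$ changes the sign of one coefficient, and a cyclic permutation of the coordinates permutes the coefficients cyclically. The map $(x,y,z)\mapsto(\hp-y,\hp-x,\hp-z)$ replaces $(A,B,C)$ by $(-A,-C,-B)$. We may therefore order the coefficients, and from now on we assume
\[
A>B\geq C\geq0\,,\qquad B>0\,.
\]
We also replace $x$ by $x-\hp$. The streamlines, which we lift to $\RR^3$ when convenient, then solve
\begin{equation}\label{ode}
\dot x=A\sin z+C\cos y\,,\qquad \dot y=A\cos z-B\cos x\,,\qquad \dot z=B\sin x+C\sin y\,.
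\end{equation}
We use $\dot x,\dot y,\dot z$ also for the components of $u$ at a point. Differentiating,
\begin{equation}\label{acc}
\begin{aligned}
\ddot x&=B(A\cos z\sin x+C\sin y\cos x)=A\dot z\cos z-C\dot y\sin y=B(\dot y\sin x+\dot z\cos x)\,,\\
\ddot y&=C(B\sin x\cos y-A\sin z\sin y)=B\dot x\sin x-A\dot z\sin z=C(\dot z\cos y-\dot x\sin y)\,,\\
\ddot z&=A(B\cos x\sin z+C\cos y\cos z)=B\dot x\cos x+C\dot y\cos y\,.
\end{aligned}
\end{equation}
We will also use the twist identity
\begin{equation}\label{twist}
\dot y\,\partial_z\dot x-\dot x\,\partial_z\dot y=A(A-B\cos x\cos z+C\cos y\sin z)\,.
\end{equation}
If $A^2>B^2+C^2$, the right side is positive everywhere, so $u$ has no zeros. Otherwise $u$ vanishes at the point $q$ given, in the notation~\eqref{abc}, by
\begin{equation}\label{q}
Be^{ix}=c+ia\,,\qquad Ce^{iy}=b-ia\,,\qquad Ae^{iz}=c-ib\,.
\end{equation}

The half-turns
\[
R_1(x,y,z):=(-x,-y,z)\,,\quad R_2(x,y,z):=(x,\pi-y,-z)\,,\quad R_3(x,y,z):=(\pi-x,y,\pi-z)
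\]
map streamlines to streamlines and reverse time~\cite{DFG}. On $\TT^3$ they commute, so they generate a finite group~$G$. Their fixed lines are the translates by $\pi\ZZ^3$ of
\[
\{x=y=0\}\,,\qquad\{y=\hp,\ z=0\}\,,\qquad\{x=z=\hp\}\,,
\]
and we call them \emph{axes}. The field is perpendicular to every axis, and a streamline that meets an axis is symmetric about it. Since $G$ is finite, \emph{a streamline that meets axes at two different times is periodic on $\TT^3$.}

\subsection{Two boxes}

Consider the boxes
\[
N:=[-\hp,\hp]\times\RR\times[-\hp,\hp]\,,\qquad K:=[0,\hp]\times[-\hp,0]\times[-\hp,0]\subset N\,.
\]
Whenever we deal with $K$ we assume that $C>0$. Three edges of $K$ lie on axes:
\[
e_1:=K\cap\{x=y=0\}\,,\quad e_2:=K\cap\{y=-\hp,\ z=0\}\,,\quad e_3:=K\cap\{x=\hp,\ z=-\hp\}\,.
\]

Let $D$ be either box. A face is \emph{upper} or \emph{lower} according to whether the coordinate that defines it is maximal or minimal there. Let $E_+$ be the set of points of the upper faces where the outward normal component of $u$ is nonnegative, and define $E_-$ in the same way with the lower faces. Both sets are closed. For $p\in D$, let $\tau(p)\in[0,\infty]$ be the supremum of the times up to which the streamline of $p$ stays in $D$. If $\tau(p)$ is finite, the position at that time lies in $E_+\cup E_-$. We write $p\in D_\pm$ if it lies in~$E_\pm$.

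\begin{lemma}\label{L.exit}
The following statements hold:
\begin{enumerate}
\item A nonconstant streamline that starts in $E_+\cup E_-$ lies outside $D$ for all small $t>0$. In particular, a nonconstant streamline that stays in $D$ during an open interval of time stays in its interior.
\item The set $E_+\cap E_-$ is empty if $D=N$. If $D=K$, it consists of the points of $e_1$ where $A\cos z\geq B$ and $A|\sin z|\geq C$.
\item The sets $D_+\setminus D_-$ and $D_-\setminus D_+$ are relatively open in $D$. Hence a connected subset of $D$ that meets both $D_+$ and $D_-$ contains a point of $D_+\cap D_-$ or a point where $\tau=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first assertion we may assume that the normal velocity on the face is zero. By~\eqref{acc}, the normal accelerations on the faces are
\begin{gather*}
\ddot x|_{x=\pm\pi/2}=\pm AB\cos z\,,\qquad \ddot z|_{z=\pm\pi/2}=\pm AB\cos x\,,\qquad \ddot x|_{x=0}=BC\sin y\,,\\
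\ddot y|_{y=0}=BC\sin x\,,\qquad \ddot y|_{y=-\pi/2}=AC\sin z\,,\qquad \ddot z|_{z=0}=AC\cos y\,.
\end{gather*}
Each of them points strictly outward, except on the edges that lie on an axis, where it has a simple zero. At a point of such an edge, $u$ is perpendicular to the edge and tangent to the face, so it is normal to the adjacent face. If $u$ points out of $D$ we are done. If it points inward, the third derivative of the normal coordinate points strictly outward.

A point of $E_+\cap E_-$ lies on an edge between an upper and a lower face. On the edges $x=-z=\pm\hp$ the component $\dot x$ points strictly inward, because $A>C$. This deals with $N$ and with $e_3$. On $e_2$ we have $\dot y\geq A-B>0$. On the edges $\{x=\hp,y=-\hp\}$, $\{y=0,z=-\hp\}$ and $\{z=0,x=0\}$ we would need, respectively,
\[
\sin z\geq0\geq\cos z\,,\qquad -\cos x\geq0\geq\sin x\,,\qquad \sin y\geq0\geq\cos y\,,
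\]
all of which are impossible in $K$. On $e_1$ the condition $\dot y\geq0\geq\dot x$ is the one stated.

Finally, $\tau$ is upper semicontinuous. If $\tau(p)<\infty$ and $p$ is a limit of points of $D_-$, its streamline meets the closed set $E_-$ no later than $\tau(p)$. By the first assertion, $p\in D_-$. The same holds for $D_+$, and the third assertion follows.
\end{proof}

In $K$ we use the variables $s:=\sin^2x$ and $r:=\sin^2y$, noting that $s$ increases with $x$ and $r$ decreases with $y$. Define the increasing functions
\[
f(r):=\frac{C^2r}{A^2-C^2+2C^2r}\,,\qquad g(s):=\frac{B^2s}{A^2-B^2+2B^2s}\,.
\]
If $\dot x=0$ then $A^2\cos^2z=A^2-C^2+C^2r$, and if $\dot y=0$ then $A^2\sin^2z=A^2-B^2+B^2s$. Comparing the squares of the two terms of $\ddot x$ and of $\ddot y$ in~\eqref{acc}, we find that in~$K$
\begin{equation}\label{signs}
\dot x=0\ \Rightarrow\ \sign\ddot x=\sign(s-f(r))\,,\qquad \dot y=0\ \Rightarrow\ \sign\ddot y=\sign(g(s)-r)\,.
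\end{equation}

\begin{lemma}\label{L.invK}
If a streamline stays in $K$ for all $t\geq0$, then $A^2\leq B^2+C^2$ and it converges to the zero~$q$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the maximal invariant subset of $K$, which is compact, and suppose that it is not empty. It suffices to show that it is a single point, since $q\in K$ whenever $u$ has zeros.

Let $s_\pm,r_\pm$ be the maxima and minima of $s,r$ on $\Lambda$. At an extremum of a coordinate on $\Lambda$ its velocity vanishes and its acceleration has a sign, so~\eqref{signs} gives
\[
s_+\leq f(r_+)\,,\qquad r_+\leq g(s_+)\,,\qquad s_-\geq f(r_-)\,,\qquad r_-\geq g(s_-)\,.
\]
Since
\[
g(f(r))=\frac{B^2C^2r}{(A^2-B^2)(A^2-C^2)+2A^2C^2r}\,,
\]
for $r>0$ the difference $g(f(r))-r$ has the sign of $r_*-r$, where $r_*:=(B^2+C^2-A^2)/(2C^2)$. If $r_->0$, it follows that $r_+\leq r_*\leq r_-$.

If $r_-=0$, take a point of $\Lambda$ with $y=0$. There $\dot y=0$ and $\ddot y\leq0$, so $x=0$ by~\eqref{signs}. This is the minimum of $x$, so $\dot x=0$. Hence $A^2=B^2+C^2$ and $r_*=0$, which forces $r_+=0$.

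In both cases $r_+=r_-$, and therefore $s_+=s_-$. Thus $x$ and $y$ are constant on $\Lambda$, and the equation $\dot x=0$ determines~$z$.
\end{proof}

\section{Periodic orbits and invariant tori}\label{S.periodic}

Where $\dot y>0$ we can use $y$ as the independent variable, and we write $'=d/dy$. The variations $(\xi,\zeta)$ of $(x,z)$ then solve a linear system with matrix
\begin{equation}\label{M}
(m_{ij})=\frac1{\dot y^2}\begin{pmatrix}-B\dot x\sin x&A(\dot y\cos z+\dot x\sin z)\\ B(\dot y\cos x-\dot z\sin x)&A\dot z\sin z\end{pmatrix}.
\end{equation}
By a \emph{quarter orbit} we mean a solution $(x(y),z(y))$, $0\leq y\leq\hp$, with $\dot y>0$, $x(0)\in\pi\ZZ$ and $z(\hp)=0$. It satisfies $\dot z(0)=\dot x(\hp)=0$. Since it joins two axes, it extends by symmetry to a streamline that is $2\pi$-periodic in~$y$.

Let $\mathsf T=(t_{ij})$ be the transfer matrix of~\eqref{M} from $y=0$ to $y=\hp$, and let $J:=\diag(1,-1)$. By symmetry, the monodromy matrix of the periodic orbit is $(J\mathsf T^{-1}J\mathsf T)^2$. The matrix $J\mathsf T^{-1}J\mathsf T$ has determinant~$1$ and trace
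\begin{equation}\label{trace}
2\,\frac{t_{11}t_{22}+t_{12}t_{21}}{t_{11}t_{22}-t_{12}t_{21}}\,.
\end{equation}
If $t_{22}\neq0$, the implicit function theorem shows that the quarter orbit persists, is locally unique, and depends analytically on the parameters. To continue it along an interval of values of $C$, it is thus enough to check this condition and to prove a priori bounds.

\subsection{A hyperbolic periodic orbit}

\begin{proposition}\label{P.hyp}
For $A^2>B^2+C^2$ there is a hyperbolic periodic orbit $\ga=\{(x_\ga(y),y,z_\ga(y))\}$ in the interior of $N$, which depends analytically on $C$ and is the line $x=z=0$ when $C=0$. It is invariant under $R_1$ and $R_2$, its multipliers are positive, and it satisfies $\dot y>0$ and $|z_\ga'|\leq1$.
\end{proposition}

\begin{proof}
Consider any quarter orbit with $x(0)=0$ and $|x|,|z|<\hp$. We claim that $\dot x\leq0\leq\dot z$. Set
\[
\phi:=\tan x+\frac{C\sin y}{\sqrt{A^2-C^2\cos^2y}}\,,\qquad \psi:=\tan z+\frac{C\cos y}{\sqrt{B^2-C^2\sin^2y}}\,,
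\]
where $\psi$ will only be used for $y<\hp$. By~\eqref{acc}, $\ddot x$ has the sign of $\phi$ when $\dot x=0$, and $\ddot z$ has the sign of $\psi$ when $\dot z=0$. The last term of $\phi$ is nondecreasing in $y$ and that of $\psi$ is nonincreasing.

Suppose that $(y_1,y_2)$ is a maximal open interval where $\dot x>0$. Then $\phi(y_1)\geq0$, either because $y_1=0$ or because $\dot x(y_1)=0$. Hence $\phi(y_2)>0$. But $\dot x(y_2)=0$ and $\ddot x(y_2)\leq0$, a contradiction. Likewise, if $(y_1,y_2)$ is a maximal open interval where $\dot z<0$, then $\dot z(y_1)=0$ and $\psi(y_1)\leq0$. Thus $z(y_2)<z(y_1)\leq0$, so $y_2<\hp$ and $\psi(y_2)<0$. This is incompatible with $\dot z(y_2)=0$ and $\ddot z(y_2)\geq0$, so the claim is proved.

It follows that $x,z\leq0$ and that $\phi(\hp),\psi(0)\geq0$. As $x$ and $z$ are monotone,
\begin{equation}\label{small}
\tan|x|\leq\frac CA\,,\qquad \tan|z|\leq\frac CB\,,\qquad A\cos z-B\geq B\Big(\frac A{\sqrt{B^2+C^2}}-1\Big)>0\,.
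\end{equation}
The last inequality is a lower bound for $\dot y$, so these are the a priori bounds we need. Moreover, the off-diagonal entries of~\eqref{M} are positive, so all the entries of $\mathsf T$ are positive. The trivial quarter orbit of $C=0$ can therefore be continued to all the values of $C$ under consideration. The trace~\eqref{trace} is larger than~$2$, so the orbit is hyperbolic with positive multipliers.

Finally, $w:=\dot y-\dot z$ is positive at $y=0$, and by~\eqref{acc}
\[
\dot w=-\dot x(B\cos x+C\sin y)-Cw\cos y\geq-Cw\cos y\,.
\]
Hence $w$ stays positive, and $|z_\ga'|\leq1$ by symmetry.
\end{proof}

\begin{proposition}\label{P.invN}
For $A^2>B^2+C^2$, the only streamline contained in $N$ is $\ga$.
\end{proposition}

\begin{proof}
The maximal invariant subset $\Lambda$ of $N$ is compact modulo the period in $y$. At a positive maximum or a negative minimum of $x$ on $\Lambda$ we have $\dot x=0$ and $x\ddot x\leq0$, so
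\[
\sqrt{A^2-C^2\cos^2y}\,|\sin x|\leq C|\sin y|\cos x\,.
\]
This gives $\tan|x|\leq C/A$ on $\Lambda$. At such an extremum of $z$ we get in the same way $B\cos x\,|\sin z|\leq C|\cos y|\cos z$, where $\cos x>0$, and $\cos x\geq|\cos y|$ because $\dot z=0$. Hence~\eqref{small} holds on $\Lambda$. In particular the streamlines in $\Lambda$ are graphs over $y$, and $|x|<\qp$.

Suppose that one of them is not $\ga$, and put $\xi:=x-x_\ga$ and $\zeta:=z-z_\ga$. By~\eqref{twist}, the slope $F(x,y,z):=\dot x/\dot y$ increases strictly with $z$ in the range~\eqref{small}. Thus $\xi'$ has the sign of $\zeta$ when $\xi=0$. When $\zeta=0$,
\begin{equation}\label{zeta}
\dot y\,\zeta'=B\int_{x_\ga}^x(\cos v-z_\ga'\sin v)\,dv
\end{equation}
has the sign of $\xi$, because $|z'_\ga|\leq1$. So the product $\xi\zeta$ has positive derivative wherever it vanishes. It is therefore positive for all large $y$, or negative for all $y$. Applying $R_1$ and $R_2$ if necessary, we may assume that $\xi,\zeta>0$ for all large~$y$.

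Consider now the scalar equation $X'=F(X,y,z_\ga(y))$, which is defined for all $X$ by~\eqref{small}. Its right side is odd about $y=\hp$ and about $y=-\hp$, so all its solutions are $2\pi$-periodic. Let $I(x,y)$ be the value at $0$ of the solution through $(x,y)$. Then $I$ is periodic in $y$, it vanishes on $\ga$, and $\partial_xI>0$. Along the streamlines in $\Lambda$,
\[
I'=\partial_xI\,\big[F(x,y,z)-F(x,y,z_\ga)\big]
\]
has the sign of $\zeta$. On our streamline $I$ thus increases to a positive limit. On its $\omega$-limit set we must have $\zeta\equiv0$ and $\xi>0$, which contradicts~\eqref{zeta}.
\end{proof}

\begin{corollary}\label{C.local}
Let $A^2>B^2+C^2$, and let $p$ be an interior point of $N$ whose forward orbit stays in $N$. Near $p$, and for nearby values of $C$, the points with this property form a piece of the stable manifold $W^s(\ga)$, which is an analytic surface that depends analytically on $C$. The same holds for backward orbits and $W^u(\ga)$.
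\end{corollary}

\begin{proof}
Let $U\subset N$ be a small neighborhood of $\ga$, so that the points whose forward orbits stay in $U$ form the local stable manifold. By Proposition~\ref{P.invN} and compactness, there is a time $t_1$ such that, for all nearby $C$, any forward orbit contained in $N$ lies in $U$ for $t\geq t_1$. By Lemma~\ref{L.exit} the orbit of $p$ is interior to $N$, so nearby orbits stay in $N$ up to time $t_1$. Near $p$, the set in question is therefore the preimage of the local stable manifold by the time-$t_1$ map.
\end{proof}

\subsection{An elliptic periodic orbit}

The next result does not depend on whether $u$ has zeros.

\begin{proposition}\label{P.tori}
For $A>B>C\geq0$ there is a periodic orbit with multipliers $e^{\pm2i\theta}$, where $\theta\in(0,\pi)$ is a nonconstant analytic function of $(A,B,C)$. For almost all these parameters, it is surrounded by a set of invariant tori of positive volume.
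\end{proposition}

\begin{proof}
Write $x=\pi+X$ and consider the quarter orbits with
\begin{equation}\label{class}
X(0)=0\,,\qquad 0\leq X<\hp\,,\qquad -\hp<z\leq0\,.
\end{equation}
When $C>0$, \eqref{acc} gives $\ddot X<0<\ddot z$ for $0<y<\hp$. Hence $\dot X>0$ on $[0,\hp)$ and $\dot z>0$ on $(0,\hp]$. This shows that nearby quarter orbits satisfy~\eqref{class} too, and it yields the a priori bounds
\begin{equation}\label{bounds}
A|\sin z|\leq C\cos y\,,\qquad B\sin X\leq C\sin y\,.
\end{equation}

Put $\mu:=A\cos z$ and $\nu:=B\cos X$, so that $\dot y=\mu+\nu$. By~\eqref{bounds}, $\mu\geq C\sin y$ and $\nu\geq C\cos y$. The entries of~\eqref{M} satisfy
\begin{align*}
\dot y^2m_{12}&=\mu\dot y-A|\sin z|\dot X=A(A+B\cos X\cos z+C\cos y\sin z)\in(0,\mu\dot y]\,,\\
-\dot y^2m_{21}&=\nu\dot y-B\dot z\sin X=B(B+A\cos z\cos X-C\sin X\sin y)\in(0,\nu\dot y]\,,
\end{align*}
and
\[
0\leq\dot y^2(m_{11}-m_{22})=B\dot X\sin X+A\dot z|\sin z|\leq(\dot X+A|\sin z|)(\dot z+B\sin X)=C^2\sin y\cos y\leq\mu\nu\,.
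\]
If a variation $(\xi,\zeta)$ has direction $(\sin\vartheta,\cos\vartheta)$, then
\[
\vartheta'=m_{12}\cos^2\vartheta+(m_{11}-m_{22})\sin\vartheta\cos\vartheta-m_{21}\sin^2\vartheta\,.
\]
This is positive when $\vartheta\in\hp\ZZ$. It is always less than~$1$, because
\[
\dot y^2(1-\vartheta')\geq\dot y\,(\nu\cos^2\vartheta+\mu\sin^2\vartheta)-\mu\nu|\sin\vartheta\cos\vartheta|>0\,.
\]
Thus each coordinate direction turns by an angle in $(0,\hp)$ along the quarter orbit, that is, $t_{11},t_{12},t_{22}>0>t_{21}$. The trace~\eqref{trace} is then $2\cos\theta$ with $\theta\in(0,\pi)$.

These estimates also apply to the quarter orbit $X=z=0$ of $C=0$. Its continuation to small $C>0$ is
\[
(X,z)=\frac{C\,(B\sin y,\,-A\cos y)}{A^2+AB+B^2}+O(C^2)
\]
in the $C^1$ norm, which satisfies~\eqref{class}. It can therefore be continued to all $C<B$, analytically in the three parameters. At $C=0$ one has $\theta=\pi\sqrt{AB}/(A+B)$, so $\theta$ is not constant.

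It follows that $\theta/\pi$ is Diophantine for almost all parameters. The return map to the plane $y=0$ preserves the area form $\dot y\,dx\wedge dz$. An elliptic fixed point of an analytic area-preserving map with Diophantine rotation number is surrounded by a set of invariant circles of positive area, with no twist hypothesis~\cite{Ru02,FK09}. These circles give the invariant tori.
\end{proof}

\section{Horseshoes in ABC flows without zeros}\label{S.chaos}

Throughout this section $A^2>B^2+C^2$. Note that then $C<A/\sqrt2$.

\subsection{A priori estimates}

The homoclinic orbit that we will follow leaves $N$ through the face $x=\hp$ and reaches the axis $\{x=\pi,\ y=0\}$ with $x$ and $y$ increasing. The next lemma shows that this monotonicity cannot be lost.

\begin{lemma}\label{L.apriori}
Suppose that a streamline satisfies $x(0)=\hp$, $|z(0)|\leq\hp$ and $\dot x(0)>0$, and that $x\leq\pi$, $\dot x\geq0$ and $\dot y\geq0$ on $[0,T)$.
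\begin{enumerate}
\item Then $\dot x$ has a positive lower bound on $[0,T)$, so $T<\infty$. Moreover, $|z|\leq\arccos(-B/A)<\pi$.
\item If in addition $\dot y(0)>0$, $x(T)=\pi$ and $y(T)\in2\pi\ZZ$, then $\dot y>0$ on $[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $|z|$ follows from $\dot y\geq0$. Wherever $|z|\geq\qp$ it gives
\[
A|\sin z|\geq\min\big\{A/\sqrt2,\sqrt{A^2-B^2}\big\}>C\,.
\]
Hence $z>-\qp$, and $\dot x$ has a positive lower bound on the set where $z\geq\qp$. Consider the function $Q:=\dot x-B(z-\qp)\cos x$. By~\eqref{acc},
\[
\dot Q=B\sin x\,\big[\dot y+(z-\qp)\dot x\big]\,.
\]
The bracket is nonnegative if $z\geq\qp$. If $|z|<\qp$, then $\dot y\geq A/\sqrt2$ and $\dot x\leq A(\sin z+\sin\qp)\leq A(z+\qp)$, so the bracket is at least $A(1/\sqrt2-\pi^2/16)>0$. Thus $Q$ is nondecreasing, and $\dot x\geq Q\geq\dot x(0)$ wherever $z\leq\qp$. This proves the first assertion.

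For the second we may assume that $C>0$, since otherwise $\dot y$ is constant. Suppose that $\dot y(t_0)=0$ for some $t_0\in(0,T]$. We first locate this point, and then show that $x$ would pass $\pi$ before $y$ reaches a multiple of~$2\pi$.

\smallskip
\noindent\emph{Step 1: the position at $t_0$.} We have $\ddot y(t_0)=0$, because $t_0$ is an interior minimum of $\dot y$ or, if $t_0=T$, by~\eqref{acc}. In both cases $\dddot y(t_0)\geq0$. Since $\ddot y=0$, there is a real number $k$ such that, at $t_0$,
\[
(A\sin z,B\sin x)=k(\cos y,\sin y)\,,\qquad(\dot x,\dot z)=(k+C)(\cos y,\sin y)\,.
\]
As $A\cos z=B\cos x$, we get $k^2\cos2y=A^2-B^2>C^2$. Hence $\cos2y>0$ and $|k|>C$. Differentiating the last expression for $\ddot y$ in~\eqref{acc},
\[
\dddot y=BC\cos x\,(\dot x\cos y-\dot z\sin y)=BC(k+C)\cos x\cos2y\,.
\]
Since $\cos x<0$, it follows that $k<-C$. Now $\dot x>0$ and $\sin x\geq0$ give $\cos y<0$ and $\sin y\leq0$. Also $\sin z>0>\cos z$. After a translation of $y$ by a multiple of $2\pi$, we conclude that
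\[
y(t_0)\in[-\pi,-\tfrac{3\pi}4)\,,\qquad z(t_0)\in(\hp,\pi)\,.
\]
By hypothesis there is then a time $t_1\in(t_0,T]$ with $y(t_1)=0$.

\smallskip
\noindent\emph{Step 2: a lower bound for $z$ on $[t_0,t_1]$.} Let $w:=\max\{\hp-z,0\}$, so that $w(t_0)=0$. Where $0<w<\qp$ we have
\begin{gather*}
\dot w=-B\sin x-C\sin y\leq C|\sin y|(1-\sin x)\,,\\
\dot x\geq C(\sqrt2\cos w-|\cos y|)\geq C|\sin y|\sqrt{\cos2w}\,,
\end{gather*}
the last step by the Cauchy--Schwarz inequality. Hence $\sqrt{\cos2w}\,\dot w\leq(1-\sin x)\dot x$. As long as $w<\qp$, this gives
\[
H(w):=\int_0^w\sqrt{\cos2v}\,dv\leq x-\hp+\cos x\leq\hp-1<0.58\,.
\]
On the other hand,
\[
H(\qp)=\frac{\sqrt\pi\,\Gamma(3/4)}{4\,\Gamma(5/4)}=0.599\dots
\]
Therefore $w<\qp$ on all of $[t_0,t_1]$. By concavity $H(w)\geq\frac34w$, so
\begin{equation}\label{intw}
\int_{t_0}^{t_1}w\,\dot x\,dt\leq\frac43\int_{\pi/2}^\pi(x-\hp+\cos x)\,dx=\frac43\Big(\frac{\pi^2}8-1\Big)<\frac13\,.
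\end{equation}

\smallskip
\noindent\emph{Step 3: the contradiction.} On $[t_0,t_1]$ we have
\[
\frac{\dot y}{\dot x}\leq\frac{Aw+B|\cos x|}{A/\sqrt2+C\cos y}\,.
\]
This is clear from~\eqref{ode} if $\qp<z\leq\hp$. If $z>\hp$, it follows by comparison with the point $(x,y,\hp)$: on the vertical segment between the two points $\dot x>0$, and $\dot y/\dot x$ decreases with $z$ by~\eqref{twist}. Clearing denominators, integrating and using~\eqref{intw},
\[
\frac{3\pi A}{4\sqrt2}\leq\frac{A|y(t_0)|}{\sqrt2}-C\sin y(t_0)\leq\frac A3+B<\frac{4A}3\,.
\]
This is false, since $3\pi/(4\sqrt2)>1.6$.
\end{proof}

\subsection{A compact family of homoclinic orbits}

Fix $A>B>0$. Let $\mathcal S$ be the set of pairs $(C,\zeta)\in[0,C_*)\times\RR$ such that the streamline that passes through $(\pi,0,\zeta)$ at $t=0$ satisfies, for some $T>0$, the following conditions:
\begin{enumerate}
\item[(a)] It lies in $N$ for all $t\leq-T$, and $x(-T)=\hp$.
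\item[(b)] $\dot x>0$ and $\dot y>0$ on $[-T,0]$.
\end{enumerate}
Such a streamline tends to $\ga$ as $t\to-\infty$ by Proposition~\ref{P.invN}. It is symmetric about the axis $\{x=\pi,\ y=0\}$, so it tends to $\ga+(2\pi,0,0)$ as $t\to\infty$. On $\TT^3$ it is homoclinic to~$\ga$.

\begin{proposition}\label{P.S}
The set $\mathcal S\cap\{C\leq C_1\}$ is compact for every $C_1<C_*$. Near each of its points, $\mathcal S$ is given by an equation $\Phi(C,0,\zeta)=0$, where $\Phi(C,y,z)$ is analytic. The corresponding homoclinic orbit is transverse if and only if $\partial_y\Phi\,\partial_z\Phi\neq0$ at $(C,0,\zeta)$.
\end{proposition}

\begin{proof}
Take a sequence in $\mathcal S\cap\{C\leq C_1\}$. Passing to a subsequence, we may assume that the parameters converge, that the times $T$ have a limit in $(0,\infty]$, and that the points where the streamlines leave $N$ converge to a point $p$, modulo $2\pi$ in $y$. The backward orbit of $p$ lies in $N$. We have $\dot x>0$ at $p$, because $\dot x=0$ would give $\ddot x=AB\cos z>0$, and the orbit would have been outside $N$ just before. By the first part of Lemma~\ref{L.apriori}, the limit time is finite, and the orbit of $p$ reaches the axis with $\dot x>0$ throughout.

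If $\dot y=A\cos z$ vanished at $p$, then $p$ would lie on an axis too. The streamline would be periodic on $\TT^3$, which is impossible because its past lies in $N$ and it reaches $x=\pi$. So the second part of Lemma~\ref{L.apriori} applies, and the limit belongs to~$\mathcal S$.

Condition (b) is open, and it implies that the streamline crosses the face $x=\hp$ transversally at a point with $|z|<\hp$. By Corollary~\ref{C.local}, the nearby points of the plane $x=\pi$ whose streamlines satisfy (a) form an arc of $W^u(\ga)$. This arc has an analytic equation $\Phi(C,y,z)=0$ with $(\partial_y\Phi,\partial_z\Phi)\neq0$. By symmetry, the trace of the stable manifold on the same plane is $\Phi(C,-y,z)=0$. The two arcs are transverse at $y=0$ exactly when $\partial_y\Phi\,\partial_z\Phi\neq0$.
\end{proof}

The next lemma is a Melnikov computation of the kind carried out in~\cite{Zi87,ZKLH,Ch95}. We include it because we need it for this particular orbit. Define $\beta>0$ by $\tanh^2\beta=B/A$. The quantity
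\[
\sigma:=\frac{2\beta}{\sinh2\beta}
\]
decreases from $1$ to $0$ as $B/A$ increases from $0$ to $1$. We let $\rho_*$ be the value of $B/A$ for which $\sigma=\qp$.

\begin{lemma}\label{L.melnikov}
The set $\mathcal S$ has exactly one point with $C=0$, and near that point it is an analytic graph over $C$. If $B/A\neq\rho_*$, the corresponding homoclinic orbit is transverse for all small $C>0$.
\end{lemma}

\begin{proof}
When $C=0$, $\dot y$ is a first integral, and it equals $\omega:=A-B$ on $\ga$. A point $(0,\zeta_0)\in\mathcal S$ must thus satisfy $\cos\zeta_0=1-2B/A$ and $0<\zeta_0<\pi$, which determines $\zeta_0$. By~\eqref{acc}, $\ddot x\pm\ddot z=\kappa^2\sin(x\pm z)$ with $\kappa:=\sqrt{AB}$. Checking the position and velocity at $t=0$, we see that the streamline through $(\pi,\eta,\zeta_0)$ is
\[
x_0(t)\pm z_0(t)=4\arctan e^{\kappa t\pm\beta}\,,\qquad y_0(t)=\eta+\omega t\,.
\]
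It satisfies (a) and (b). The trace of $W^u(\ga)$ on the plane $x=\pi$ is therefore, for small $C$, a graph $z=Z(\eta,C)$ with $Z(\eta,0)=\zeta_0$. It remains to show that $\partial_\eta\partial_CZ(0,0)\neq0$.

Let $h(t,\eta)$ be the derivative of $\dot y$ with respect to $C$, at $C=0$, along the streamlines through $(\pi,\eta,Z(\eta,C))$. Then $h=B\sin x_0\,\partial_Cx-A\sin z_0\,\partial_Cz$. This tends to $0$ as $t\to-\infty$, because $x_0,z_0$ decay exponentially while derivatives with respect to $C$ grow at most linearly on the unstable manifold. By~\eqref{acc}, $\dot h=\dot z_0\cos y_0-\dot x_0\sin y_0$. Since $h(0,\eta)=-A\sin\zeta_0\,\partial_CZ(\eta,0)$, we obtain
\[
A\sin\zeta_0\;\partial_\eta\partial_CZ(0,0)=\int_{-\infty}^0(\dot x_0\cos\omega t+\dot z_0\sin\omega t)\,dt\,.
\]
The integrand is even, $\dot x_0\pm\dot z_0=2\kappa\sech(\kappa t\pm\beta)$ and $\omega\beta/\kappa=\sigma$. From the Fourier transform of the hyperbolic secant, the integral equals
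\[
\pi\sech\Big(\frac{\pi\omega}{2\kappa}\Big)(\cos\sigma-\sin\sigma)\,,
\]
which vanishes only if $\sigma=\qp$.
\end{proof}

\subsection{Proof of the second part of Theorem~\ref{T.chaos}}

By Proposition~\ref{P.S}, $\mathcal S$ is a closed analytic subset of $[0,C_*)\times\RR$. It is not the whole strip, so it has empty interior. By Puiseux's theorem, near each nonisolated point with $C>0$ it is a finite union of branches that meet only at that point. Each branch is the image of an open interval under an injective analytic map.

Separating the branches and discarding isolated points, we obtain a one-dimensional manifold on which $C$ is a proper function with values in $[0,C_*)$. By Lemma~\ref{L.melnikov} its boundary is a single point, which lies over $C=0$. The component $\Gamma$ of that point is not compact, since a compact one-dimensional manifold has an even number of boundary points. Hence $C$ takes every value of $[0,C_*)$ on~$\Gamma$.

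In each of the above parametrizations, the nontransverse orbits are the zeros of the analytic function $\partial_y\Phi\,\partial_z\Phi$. Since $\Gamma$ is connected, they form either all of $\Gamma$ or a closed discrete subset. Lemma~\ref{L.melnikov} excludes the first case. By properness, only finitely many of them lie over $[0,C_1]$. For every other $C\in[0,C_1]$ the flow has a transverse homoclinic orbit.

The set of chaotic parameters is open, so the last assertion of the theorem follows from Fubini's theorem. \qed

\subsection{Proof of the first part of Theorem~\ref{T.chaos}}

Assume now that $A\leq B+C$. We study the streamlines that start on the axis
\[
\ell:=\{x=\hp,\ z=-\hp\}\,,
\]
which is an edge of $N$ and contains~$e_3$.

\begin{lemma}\label{L.both}
The axis $\ell$ meets both $N_-$ and $N_+$.
\end{lemma}

\begin{proof}
As $u$ is perpendicular to $e_3$, one endpoint of this edge is in $K_+$ and the other is in $K_-$. By Lemmas~\ref{L.exit} and~\ref{L.invK}, some streamline travels inside $K$ from $e_3$ to $e_1$. It is symmetric under $R_1$, so it continues inside $N$ up to the edge $x=z=-\hp$, where $\dot x<0$. Its starting point is therefore in~$N_-$.

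Now consider the streamline that starts at $(\hp,\eta,-\hp)$, with $0\leq\eta\leq\hp$. Initially $\dot x<0<\dot z$, $\dot y=0<\ddot y$ and
\[
\dot x+\dot z=B-A+C(\cos\eta+\sin\eta)\geq0\,.
\]
If $\eta<\hp$, it enters the open cube $\Omega:=(0,\hp)\times(0,\hp)\times(-\hp,0)$. There
\[
\ddot x+\ddot z=AB\sin(x+z)+C(B\sin y\cos x+A\cos y\cos z)>AB\sin(x+z)\,.
\]
While the streamline is in $\Omega$, the function $x+z$ is thus positive, increasing and convex. Consequently $x>|z|$, and $\dot y,\dot z,\ddot x>0$. The streamline leaves $\Omega$ in finite time, and can only do so through $y=\hp$, $z=0$ or $x=\hp$. In the last two cases $\dot x\geq0$ at that moment.

Hence there is a first time $t_\eta$ at which $\dot x=0$ or $y=\hp$, and the streamline lies in $\overline\Omega$ until then. The set of $\eta$ for which only the first equation holds at $t_\eta$ is relatively open in $[0,\hp]$, because $\ddot x>0$. So is the set for which only the second holds, because $\dot y>0$, or $\ddot y>0$ if $\eta=\hp$. The latter set contains $\hp$. Let us check that it does not contain~$0$. In $\overline\Omega$,
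\[
\dot y\leq C+B(1-\cos x)\leq C+B\sin x\,,
\]
so $\dot z\geq\dot y\sin y$. Along our streamline this gives
\[
\ddot x=B(\dot y\sin x+\dot z\cos x)\geq B\dot y\sin y\,.
\]
If $\eta=0$ and $y(t_\eta)=\hp$, integration yields $\dot x(t_\eta)\geq C-A+B\geq0$, as we wanted.

By connectedness, there is some $\eta$ for which both equations hold at $t_\eta$. At that time $y=\hp$ and $z=0$, so the streamline is symmetric under $R_2$. It continues inside $N$ up to the edge $x=z=\hp$, where $\dot x>0$. Its starting point is in~$N_+$.
\end{proof}

A point of $\ell$ with $\tau=\infty$ is not in $E_+\cup E_-$, so its streamline enters the interior of $N$ transversally. By Corollary~\ref{C.local} these points form an analytic subset of $\ell$, which is discrete by Lemma~\ref{L.both}. By Lemma~\ref{L.exit}, one of them, $p$, has points of $N_+$ immediately on one side and points of $N_-$ immediately on the other.

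The two local branches of $W^u(\ga)\setminus\ga$ are connected, and they lie in $N_+\cup N_-$ by Proposition~\ref{P.invN}. So each branch lies in just one of these open sets. Streamlines that start near $p$ on the same side of $W^s(\ga)$ follow the same branch, and thus belong to the same set. We conclude that $\ell$ crosses from one side of $W^s(\ga)$ to the other at~$p$.

From now on we work on $\TT^3$. The half-turn $R_3$ fixes $\ell$. It maps $\ga$ to a hyperbolic periodic orbit $\tilde\ga$, along which $\dot y<0$, and it maps $W^s(\ga)$ to $W^u(\tilde\ga)$.

\begin{lemma}\label{L.noconn}
The manifolds $W^u(\tilde\ga)$ and $W^s(\ga)$ have no open piece in common.
\end{lemma}

\begin{proof}
Let $\alpha$ be the 1-form dual to $u$. Since $\curl u=u$, we have $i_ud\alpha=0$, so $\alpha$ is closed on every invariant surface. Also, $\alpha(u)=|u|^2$ has a positive lower bound.

Suppose that two branches share an open piece. Choose transverse circles $S^u\subset W^u(\tilde\ga)$ and $S^s\subset W^s(\ga)$ that meet each streamline of these branches once. Let $I\subset S^u$ be a maximal open arc whose points flow into $S^s$ in a time that depends continuously on the point. The resulting map $I\to S^s$ is injective. By Stokes' theorem, the integrals of $\alpha$ along two of the connecting segments differ by integrals over an arc of $S^u$ and an arc of $S^s$. These are bounded, so the connecting times are bounded.

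It follows that the endpoints of $I$ also flow into $S^s$, and by analyticity the two surfaces continue to coincide past them. Hence $I=S^u$. This circle is homotopic to $\tilde\ga$ in $W^u(\tilde\ga)$, and to a multiple of $\ga$ in $W^s(\ga)$. The multiple is $-1$, because $y$ increases by $2\pi$ along $\ga$ and decreases by $2\pi$ along $\tilde\ga$. Therefore $\int_{\tilde\ga}\alpha=-\int_\ga\alpha$, which is absurd since both integrals are positive.
\end{proof}

Take the plane through $p$ orthogonal to $u(p)$, with coordinates $(y,n)$ such that $\ell=\{n=0\}$. The traces of $W^s(\ga)$ and $W^u(\tilde\ga)$ on it are analytic arcs that are exchanged by $n\mapsto-n$. If they are not perpendicular to $\ell$, they are graphs $n=\pm\chi(y)$, where $\chi$ changes sign at $p$. If they are perpendicular, they are graphs $y=\chi(\pm n)$, and the odd function $\chi(n)-\chi(-n)$ is not identically zero by Lemma~\ref{L.noconn}. In both cases the arcs cross each other, with a contact of finite order.

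The involution $R_3R_1$ of $\TT^3$ has no fixed points, preserves $u$ and exchanges $\ga$ and $\tilde\ga$. On the quotient, we have thus found a hyperbolic periodic orbit of an analytic volume-preserving flow whose stable and unstable manifolds cross topologically. Such a crossing implies the existence of a transverse homoclinic orbit; see~\cite{CR80}, or combine~\cite{BW95} with~\cite{Ka80}. This orbit lifts to a transverse homoclinic orbit or to a transverse heteroclinic cycle on $\TT^3$, so $u$ is chaotic. \qed

\section{Nonintegrability of ABC flows with zeros}\label{S.zeros}

In this section $A>B>C>0$ and $A^2\leq B^2+C^2$, so that $0\leq a<b<c$. On the cube $K$ the matrix
\[
Du=\begin{pmatrix}0&-C\sin y&A\cos z\\ B\sin x&0&-A\sin z\\ B\cos x&C\cos y&0\end{pmatrix}
\]
has nonnegative entries, and each column has sum at least $C$. In the interior of $K$ the off-diagonal entries are positive. We order vectors componentwise.

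The difference of two streamlines in $K$ solves a linear equation whose matrix is an average of $Du$. If the difference is initially nonnegative and nonzero, it is therefore nondecreasing while both streamlines remain in $K$, and the sum of its components grows at least like $e^{Ct}$. Hence the closed set
\[
\Sigma:=\{p\in K:\tau(p)=\infty\}
\]
\emph{contains no two distinct ordered points.} By Lemma~\ref{L.invK}, all the streamlines in $\Sigma$ converge to $q$. By Lemma~\ref{L.exit}, $E_+\cap E_-\subset\{q\}$, so $K$ is the disjoint union of $\Sigma$ and the relatively open sets $K_+$ and~$K_-$.

\subsection{Heteroclinic orbits}

Each edge $e_j$ has one endpoint in $K_+$ and the other in $K_-$, so it contains a point $p_j\in\Sigma$. Let $\Gamma_j$ be the forward orbit of $p_j$. By symmetry, it is half of a heteroclinic orbit between two zeros. If $a=0$, then $p_1=q$ and we discard $\Gamma_1$. We are left with three nonconstant orbits if $a>0$, and two if $a=0$. They lie in the interior of $K$ for $t>0$. They belong to distinct streamlines, since a streamline that meets two axes is periodic.

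By~\eqref{q},
\[
Du(q)=\begin{pmatrix}0&a&c\\a&0&b\\c&b&0\end{pmatrix},
\]
with eigenvalues $-\la_2$, $-\la_1$ and $\la_1+\la_2$. The polynomial~\eqref{cubic} satisfies $P(0)\geq0$ and $P(c)=-c(b-a)^2<0$, so $0\leq\la_1<c<\la_2$. An eigenvector for $-\la_2$ is
\[
v_2:=(bc-a\la_2,\ \la_2^2-c^2,\ ac-b\la_2)\,.
\]
Its components have signs $(+,+,-)$. Only the first sign needs checking, and only for $a>0$. In that case $bc/a>c$ and $P(bc/a)=bc(b^2-a^2)(c^2-a^2)/a^3>0$, so $\la_2<bc/a$.

\begin{lemma}\label{L.strong}
The direction of the velocity along $\Gamma_j$ does not converge to that of $\pm v_2$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $(\dot x,\dot y,\dot z)$ has signs $(+,+,-)$ for large $t$. One component of $u$ vanishes at $p_j$, so there is a last time $t_0\geq0$ at which some component vanishes. After $t_0$, $x$ and $y$ increase to their values at $q$, where $s=f(r)$ and $r=g(s)$ by~\eqref{signs}. At $t_0$ we therefore have $s<f(r)$ and $g(s)<r$.

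By~\eqref{signs}, $\dot x(t_0)=0$ would imply $\ddot x(t_0)<0$, which is impossible because $\dot x>0$ afterwards. For the same reason $\dot y(t_0)\neq0$. Hence $\dot z(t_0)=0$, and then $\cos x>0$ because $B>C$. This gives $\ddot z=B\dot x\cos x+C\dot y\cos y>0$ at $t_0$, although $\dot z<0$ afterwards. The signs $(-,-,+)$ are excluded in the same way, with the inequalities for $s$, $r$ and the accelerations reversed.
\end{proof}

\begin{lemma}\label{L.singular}
Let $V\subset\TT^3$ be a set that contains $\Sigma$ and is invariant under the flow and under $G$. Then $V$ is not a smooth surface near any point of~$\Gamma_j$.
\end{lemma}

\begin{proof}
Otherwise, by invariance, $V$ is a smooth surface near every point of $\Gamma_j$. Its tangent plane at $p_j$ is invariant under the half-turn about $e_j$, so it either contains this edge or is orthogonal to it. In both cases it contains a coordinate vector. Let $p$ be the image of $p_j$ at time~$1$. The linearized flow sends that coordinate vector to a tangent vector of $V$ at $p$ whose three components are positive. Hence there are points $p'\in V$ arbitrarily close to $p$ with $p'>p$. They cannot be in $\Sigma$. We will reach a contradiction by showing that $V$ and $\Sigma$ coincide near~$p$.

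Put $\mathbf1:=(1,1,1)$ and take a small $\varepsilon>0$. The point $p+\varepsilon\mathbf1$ is not in $\Sigma$, and its streamline stays strictly above that of $p$ while it is in $K$. It cannot reach a lower face, so $p+\varepsilon\mathbf1\in K_+$. Similarly $p-\varepsilon\mathbf1\in K_-$. For every small vector $w\perp\mathbf1$, the segment $p+w+[-\varepsilon,\varepsilon]\mathbf1$ then joins $K_-$ to $K_+$, so it contains a point of $\Sigma$. This point is unique because the segment is totally ordered, and it depends continuously on $w$ because $\Sigma$ is closed. Thus $\Sigma$ contains a topological surface through $p$. By invariance of domain, this surface is a neighborhood of $p$ in~$V$.
\end{proof}

\subsection{Proof of Theorem~\ref{T.zeros}}

Let $F$ be a nonconstant analytic first integral, and let $V$ be the zero set of
\[
\prod_{R\in G}\big(F\circ R-F(q)\big)\,.
\]
This is a proper analytic subset of $\TT^3$, and it satisfies the hypotheses of Lemma~\ref{L.singular}.

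We use two standard facts about semianalytic sets~\cite{BM88}. First, $V$ is an analytic surface outside a closed semianalytic subset of dimension at most~$1$. Second, such a subset is, near $q$, a finite union of arcs that meet only at $q$, each of which is the image of $[0,1)$ under an analytic map. By Lemma~\ref{L.singular}, each orbit $\Gamma_j$ coincides near $q$ with one of these arcs, without its endpoint.

In particular, $\Gamma_j$ has a tangent half-line at $q$, spanned by a vector $v$, and the direction of its velocity tends to that of $-v$. Hence $Du(q)v=-\la v$ for some $\la\geq0$. Lemma~\ref{L.strong} excludes $\la=\la_2$, so all these orbits are tangent to the eigenline of $-\la_1$. Two of them are tangent to the same half-line. If $a>0$, this is because there are three orbits. If $a=0$, it is because $q$ lies on the face $x=0$ and the eigenline is spanned by $(b,-c,0)$, so only one of its halves points into~$K$.

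Take linear coordinates $(\rho,w)\in\RR\times\RR^2$ centered at $q$ in which this half-line is $\{\rho>0,\ w=0\}$ and the field is $(U,W)$, with
\[
U=-\la_1\rho+O(\rho^2+|w|^2)\,,\qquad W=Lw+O(\rho^2+|w|^2)\,,\qquad L:=\diag(-\la_2,\la_1+\la_2)\,.
\]
Near $q$ the two orbits are the graphs of distinct convergent Puiseux series $w_1(\rho),w_2(\rho)$, which are $o(\rho)$. Their difference $\delta:=w_1-w_2$ has a leading term $\delta_0\rho^m$, with $\delta_0\in\RR^2\setminus\{0\}$ and $m>1$ rational.

Let $U_i,W_i$ be the values of $U,W$ on the two graphs. Invariance means that $W_i=U_iw_i'$, where now $'=d/d\rho$. Subtracting,
\[
W_1-W_2=U_1\delta'+(U_1-U_2)w_2'\,.
\]
As $\rho\to0$ we have $W_1-W_2=(L+o(1))\delta$, $U_1=(-\la_1+o(1))\rho$ and $U_1-U_2=o(|\delta|)$. Dividing by $\rho^m$ and passing to the limit,
\[
L\delta_0=-m\la_1\delta_0\,.
\]
The only nonpositive eigenvalue of $L$ is $-\la_2$. Hence $\la_2=m\la_1$, contrary to the hypothesis. \qed

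\subsection{Proof of Theorem~\ref{T.main}}

Up to symmetries and a null set, we may assume that $A>B>C>0$ and $A^2\neq B^2+C^2$. The second item is Proposition~\ref{P.tori}. If $A^2>B^2+C^2$, the flow is chaotic for almost all parameters by Theorem~\ref{T.chaos}. This proves the third item, and also the first one in this range.

The remaining parameters correspond, through the analytic change of variables~\eqref{abc}, to the connected set $\{0<a<b<c\}$. On this set $\la_1/\la_2$ is a positive analytic function, and it is not constant because it tends to $0$ as $a\to0$. It is therefore irrational almost everywhere, and Theorem~\ref{T.zeros} completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Ar65} V.I. Arnold, Sur la topologie des \'ecoulements stationnaires des fluides parfaits, C. R. Acad. Sci. Paris 261 (1965) 17--20.

\bibitem{BFP} P. Berger, A. Florio, D. Peralta-Salas, Steady Euler flows on $\RR^3$ with wild and universal dynamics, Comm. Math. Phys. 401 (2023) 937--983.

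\bibitem{BM88} E. Bierstone, P.D. Milman, Semianalytic and subanalytic sets, Publ. Math. IH\'ES 67 (1988) 5--42.

\bibitem{BW95} K. Burns, H. Weiss, A geometric criterion for positive topological entropy, Comm. Math. Phys. 172 (1995) 95--118.

\bibitem{Ch95} C. Chicone, A geometric approach to regular perturbation theory with an application to hydrodynamics, Trans. Amer. Math. Soc. 347 (1995) 4559--4598.

\bibitem{CR80} R.C. Churchill, D.L. Rod, Pathology in dynamical systems III: analytic Hamiltonians, J. Differential Equations 37 (1980) 23--38.

\bibitem{Co78} C. Conley, \emph{Isolated invariant sets and the Morse index}, AMS, Providence, 1978.

\bibitem{Da73} E.N. Dancer, Global structure of the solutions of non-linear real analytic eigenvalue problems, Proc. London Math. Soc. 27 (1973) 747--765.

\bibitem{DFG} T. Dombre, U. Frisch, J.M. Greene, M. H\'enon, A. Mehr, A.M. Soward, Chaotic streamlines in the ABC flows, J. Fluid Mech. 167 (1986) 353--391.

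\bibitem{EKP} A. Enciso, W. Kepplinger, D. Peralta-Salas, Isolated steady solutions of the 3D Euler equations, arXiv:2407.12938.

\bibitem{EPR} A. Enciso, D. Peralta-Salas, \'A. Romaniega, Beltrami fields exhibit knots and chaos almost surely, arXiv:2006.15033.

\bibitem{FK09} B. Fayad, R. Krikorian, Herman's last geometric theorem, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009) 193--219.

\bibitem{He66} M. H\'enon, Sur la topologie des lignes de courant dans un cas particulier, C. R. Acad. Sci. Paris 262 (1966) 312--314.

\bibitem{HZD} D.-B. Huang, X.-H. Zhao, H.-H. Dai, Invariant tori and chaotic streamlines in the ABC flow, Phys. Lett. A 237 (1998) 136--140.

\bibitem{Ka80} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980) 137--173.

\bibitem{LV} J. Llibre, C. Valls, A note on the first integrals of the ABC system, J. Math. Phys. 53 (2012) 023505.

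\bibitem{MP} A.J. Maciejewski, M. Przybylska, Non-integrability of ABC flow, Phys. Lett. A 303 (2002) 265--272.

\bibitem{Mo73} J. Moser, \emph{Stable and random motions in dynamical systems}, Princeton University Press, Princeton, 1973.

\bibitem{Ru02} H. R\"ussmann, Stability of elliptic fixed points of analytic area-preserving mappings under the Bruno condition, Ergodic Theory Dynam. Systems 22 (2002) 1551--1573.

\bibitem{Sm95} H.L. Smith, \emph{Monotone dynamical systems}, AMS, Providence, 1995.

\bibitem{SL} W. Szumi\'nski, J. Llibre, Dynamics, periodic orbits and $C^1$ non-integrability of the ABC flow, arXiv:2609.17449.

\bibitem{XYZ} J. Xin, Y. Yu, A. Zlato\v s, Periodic orbits of the ABC flow with $A=B=C=1$, SIAM J. Math. Anal. 48 (2016) 4087--4093.

\bibitem{ZKLH} X.-H. Zhao, K.-H. Kwek, J.-B. Li, K.-L. Huang, Chaotic and resonant streamlines in the ABC flow, SIAM J. Appl. Math. 53 (1993) 71--77.

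\bibitem{Zi87} S.L. Ziglin, Splitting of the separatrices and the nonexistence of first integrals in systems of differential equations of Hamiltonian type with two degrees of freedom, Izv. Akad. Nauk SSSR Ser. Mat. 51 (1987) 1088--1103.

\bibitem{Zi96} S.L. Ziglin, The ABC-flow is not integrable for $A=B$, Funct. Anal. Appl. 30 (1996) 137--138.

\bibitem{Zi03} S.L. Ziglin, An analytic proof of the nonintegrability of the ABC-flow for $A=B=C$, Funktsional. Anal. i Prilozhen. 37 (2003), no.~3, 77--80.

\end{thebibliography}

\end{document}
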